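\documentclass[12pt]{article}
\usepackage[top=2.75cm, bottom=2.75cm, left=2.75cm, right=2.75cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newtheorem{prop}{Proposition}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{dfn}[prop]{Definition}
\newtheorem{thm}[prop]{Theorem}

\def\G{{\cal G}}
\def\W{{\cal W}}
\def\N{{\cal N}}
\def\A{{\cal A}}
\def\B{{\cal B}}
\def\M{{\cal M}}
\def\LS{{\cal P}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\C{{\mathbb C}}
\def\g{{\mathfrak g}}
\def\m{{\mathfrak m}}
\def\bm{{\bf m}}
\def\bt{{\bf t}}
\def\src{{\sf s}}
\def\rng{{\sf r}}
\def\Ad{{\rm Ad}}
\def\wt{{\rm wt}}
\def\ch{{\rm ch}}

\begin{document}

\begin{center}
{\LARGE\bf On the quantization of the symplectic\\[2mm] groupoid of a flag manifold}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vspace{8mm}

\centerline{\bfseries Abstract}
\noindent We construct a multiplicative real polarization, with singularities, on the symplectic groupoid of every flag manifold of a compact semisimple Lie group with the Bruhat--Poisson structure. Its Bohr--Sommerfeld leaves are indexed by pairs of Lakshmibai--Seshadri paths. Their convolution algebra is isomorphic to the $C^*$-algebra of the quantum flag manifold, equivariantly for the maximal torus.

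\bigskip
\noindent {\bf Keywords:} Symplectic groupoids, Poisson homogeneous spaces, Geometric quantization, Quantum flag manifolds, Path model.

\noindent {\bf MSC:} 53D17, 53D50, 22A22, 17B37, 46L65

\section{Introduction}

In the program of Karasev and Weinstein, a symplectic groupoid is the classical model of an algebra. Geometric quantization should turn the groupoid into a vector space, and its multiplication into a product. Hawkins \cite{H} made this precise by means of polarizations compatible with the multiplication. For a real polarization the Bohr--Sommerfeld leaves should form a new groupoid, whose convolution algebra is the quantization. The difficulty is that no general method produces such polarizations.

The homogeneous spaces of compact quantum groups are the natural test, because their $C^*$-algebras are known in advance \cite{So,SD,NT}. With this test in view, Bonechi, Ciccoli, Staffolani and Tarlini \cite{BCST} built the symplectic groupoids of the underlying Poisson manifolds and proposed to recover the $C^*$-algebras from them. The integration problem has since been solved for all Poisson homogeneous spaces \cite{BIL}. The quantization has been carried out for the Podle\'s sphere \cite{BCST2} and for complex projective spaces \cite{BCQT}, where it gives the groupoids of Sheu \cite{Sh}. The polarization of \cite{BCQT} comes from a bihamiltonian system, further studied in \cite{BQT}, which exists only on hermitian symmetric spaces \cite{KRR}. To our knowledge no multiplicative polarization was available beyond this class, even for $SU(3)/T$. On the quantum side, crystal bases have recently provided graphs and groupoids for the limit $q=0$ in every Lie type \cite{MY,SY}.

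In this paper we carry out the program for all flag manifolds of all compact semisimple groups. We construct a continuous map from the flag manifold to the space of increasing paths in the Bruhat order. It is an integrable system on every symplectic leaf, the jump times of the path are its action variables, and it lifts to a multiplicative integrable system on the symplectic groupoid (Theorem \ref{thm_system}). The Bohr--Sommerfeld condition turns out to be the integrality condition defining Lakshmibai--Seshadri paths. The convolution algebra of the Bohr--Sommerfeld groupoid is the $C^*$-algebra of the quantum flag manifold, by an isomorphism that respects the torus action and matches each leaf with its Soibelman representation (Theorem \ref{thm_quantization}).

The construction is dynamical. The symplectic leaves are the stable manifolds of a dressing flow, and the symplectic form of a leaf is the integral of the Kirillov--Kostant--Souriau form along the trajectories. Far out in a leaf, a trajectory rests for long times near a chain of fixed points, and the times at which it passes from one to the next almost commute. We make them commute exactly by pushing points to infinity along a Liouville flow and rescaling.

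Section 2 fixes the meaning of polarization and of the Bohr--Sommerfeld condition. Section 3 describes the symplectic groupoid and the flow. Section 4 constructs the polarization. In section 5 we compute the Bohr--Sommerfeld groupoid and its algebra, give an example and compare with earlier constructions.

\section{Preliminaries on multiplicative integrable systems}

In this section we set up the quantization procedure, which follows \cite{BCQT}.

Let $\G$ be a symplectic groupoid over $X$ with connected source fibres, and let $\src,\rng$ be its source and range maps. Its orbits are the symplectic leaves of $X$. Over a leaf $(S,\omega)$ the symplectic form of $\G$ restricts on $\G|_S=\src^{-1}(S)$ to $\pm(\rng^*\omega-\src^*\omega)$. The sign depends on conventions and will play no role.

Already for the Podle\'s sphere the real polarization of \cite{BCST2} is singular. One therefore describes a polarization by the functions that are constant on its leaves.

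\begin{dfn}\label{def_system}
A {\bf multiplicative integrable system} on $\G$ is a continuous map $F:\G\to\R^n$ such that
\begin{itemize}
\item[i)] the image $\G_F$, with the topology induced from $\R^n$, is a topological groupoid and $F:\G\to\G_F$ is a morphism;
\item[ii)] for every symplectic leaf $S$ there is an open subset of full measure of $\G|_S$, which is a union of level sets, on which $F$ is a smooth fibration whose fibres are connected lagrangian submanifolds of $\G$.
\end{itemize}
\end{dfn}

The level sets in $ii$) are called {\it regular}. Suppose that $\G$ is simply connected and that its symplectic form is $d\Theta$. Given $\hbar>0$, the {\it holonomy} of a regular level set is the character $\exp(\frac{i}{\hbar}\oint\Theta)$ of its first homology group. A level set over $S$ is {\it Bohr--Sommerfeld} if its value lies in the closure of a connected component of the regular values over $S$, and the holonomy tends to $1$ as we approach it within that component. In our case the components are convex, so that the holonomies can be compared. On regular level sets this is the usual condition. On singular ones it asks that the continuous extension of the action variables be integral, as in \cite{GS}.

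We denote by $\G_F^{bs}\subset\G_F$ the set of Bohr--Sommerfeld level sets. When it is an \'etale groupoid, the quantization of $X$ is $C^*(\G_F^{bs})$.

\section{The symplectic groupoid of a flag manifold}

In this section we recall the Bruhat--Poisson structure and its groupoid, and we introduce the flow on which the construction rests.

Let $G$ be a simply connected complex semisimple group with Iwasawa decomposition $G=KAN$. Let $T\subset K$ be the maximal torus, $B=TAN$ the Borel subgroup and $W$ the Weyl group. We normalize the invariant form on $\g$ by $(\alpha,\alpha)=2$ for short roots. Its imaginary part puts $\mathfrak k$ and $\mathfrak a\oplus\mathfrak n$ in duality.

We identify $K$ with $G/AN$, so that $G$ acts on $K$, and we write $\xi_K$ for the vector field generated by $\xi\in\g$. The standard Poisson Lie structure of $K$ is
\begin{equation}\label{piK}
\pi_K=\sum_i(e_i)_K\otimes(e^i)_K\;,
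\end{equation}
where $e_i\in\mathfrak k$ and $e^i\in\mathfrak a\oplus\mathfrak n$ are dual bases. Equivalently, $\pi_K(\theta_\xi,\cdot)=\xi_K$ for $\xi\in\mathfrak a\oplus\mathfrak n$, where $\theta_\xi={\rm Im}(\xi,dk\,k^{-1})$. We fix the sign of the symplectic form $\omega$ of a leaf by $\iota_{\xi_K}\omega=\theta_\xi$.

Let $\Lambda$ be a dominant integral weight and define $H\in\mathfrak a$ by $\alpha(H)=(\alpha,\Lambda)$. These numbers are integers. Let $L$ be the centralizer of $H$ in $K$, let $P=LAN$ be the corresponding parabolic subgroup, $U$ its unipotent radical and $P^-$ the opposite parabolic subgroup. The flag manifold is
$$X=L\backslash K\;,$$
with the Poisson structure for which the projection $p:K\to X$ is Poisson. Every flag manifold of $K$ arises in this way. The torus $T$ acts on $X$ by right translations.

Let $\W$ be the set of minimal representatives of $W/W_\Lambda$, where $W_\Lambda$ is the stabilizer of $\Lambda$. With the Bruhat order it is a poset graded by the length $\ell$. If $w$ covers $v$ in $\W$, then $w=vs_\beta$ for a positive root $\beta$, and we put
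$$b(v,w)=\langle\Lambda,\beta^\vee\rangle\in\Z_{>0}\;.$$
For $w\in\W$ choose a representative $\dot w\in K$ and put $x_w=p(\dot w^{-1})$. By \cite{LW}, $p$ maps the symplectic leaf $AN\cdot\dot w^{-1}$ of $K$ isomorphically onto a leaf $X_w$ of $X$. These are all the leaves of $X$, and $\overline{X_w}=\bigcup_{v\le w}X_v$.

The subgroup of $AN$ integrating $\mathfrak l^\perp$ is $U$. The reduction theorem of \cite{BCST} therefore gives the symplectic groupoid of $X$ in the form
\begin{equation}\label{groupoid}
\G=L\backslash(U\times K)\;,\qquad \src[n,k]=p(k)\;,\qquad\rng[n,k]=p(n^{-1}\cdot k)\;,
\end{equation}
where $l(n,k)=(lnl^{-1},lk)$. It retracts onto the lagrangian submanifold of units. Hence it is simply connected and its symplectic form is exact.

The action of $\exp(-tH)$ on $K$ commutes with left translations by $L$ and with right translations by $T$. It descends to a $T$-equivariant flow $\psi_t$ on $X$, whose generator we call $V$. The form $\theta_H$ is $L$-invariant and constant on the generators of $L$. Thus $d\theta_H=p^*\kappa$, where $\kappa$ is the Kirillov--Kostant--Souriau form of $\Lambda$.

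\begin{prop}\label{prop_flow}
\begin{itemize}
\item[i)] Around each $x_w$ there is a smooth chart $\chi_w$ in which
$$\psi_t\chi_w(y,z)=\chi_w(e^{-tD_+}y,e^{tD_-}z)\;,$$
with $D_\pm$ diagonal matrices of positive integers.
\item[ii)] The stable manifold of $x_w$ is $X_w$. It is transverse to the unstable manifold $X^v$ of $x_v$, and $\overline{X^v}=\bigcup_{u\ge v}X^u$. The manifold $R_{v,w}=X^v\cap X_w$ is nonempty exactly when $v\le w$, and then it is connected of dimension $2(\ell(w)-\ell(v))$.
\item[iii)] If $w$ covers $v$, then $R_{v,w}$ is a cylinder rotated by $T$, and $\int_{R_{v,w}}\kappa=\pm2\pi b(v,w)$.
\item[iv)] The symplectic form of $X_w$ is $\omega=\int_0^\infty\psi_t^*\kappa\,dt$.
\item[v)] For $f,h\in C^\infty(X)$ the brackets $\{f\circ\psi_t,h\circ\psi_s\}$ are bounded uniformly in $s,t\ge0$.
\item[vi)] For $\sigma$ in a compact subset of $\G$ and $t\geq0$ we have ${\rm dist}(\psi_t\src(\sigma),\psi_t\rng(\sigma))\le Ce^{-t}$.
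\end{itemize}
\end{prop}

\begin{proof}
Let $\m_w^\pm$ be the sum of the root spaces $\g_\alpha$ with $\pm\alpha(H)>0$ and $w\alpha<0$. For $(y,z)\in\m_w^+\oplus\m_w^-$ put $\chi_w(y,z)=p(\exp(y+z)\cdot\dot w^{-1})$. Since $A$ fixes the point $\dot w^{-1}$ of $G/AN$, this map intertwines $\Ad_{\exp(-tH)}$ with $\psi_t$. The tangent space at $x_w$ is the quotient of $\g$ by $\mathfrak l+\Ad_{\dot w^{-1}}(\mathfrak a\oplus\mathfrak n)=\mathfrak l_\C+\Ad_{\dot w^{-1}}\mathfrak n$, and $\m_w^+\oplus\m_w^-$ is a complement of this subspace. This proves $i$).

Since $w$ sends the positive roots of $L$ to positive roots, we have $\chi_w(\m_w^+)=X_w$. Moreover the preimages in $K$ of $X_w$ and of $X^v=\chi_v(\m_v^-)$ are the orbits $P\cdot\dot w^{-1}$ and $P^-\cdot\dot v^{-1}$. They are transverse because $\mathfrak p+\mathfrak p^-=\g$, and the closure relations come from the Bruhat decomposition. The projection $K\to G/B$ identifies the leaf $AN\cdot\dot w^{-1}$ with $Bw^{-1}B/B$, and so identifies $R_{v,w}$ with $(Bw^{-1}B\cap P^-v^{-1}B)/B$. This is a dense Zariski open subset of the Richardson variety of the interval $[v^{-1},w^{-1}]$, which is irreducible of complex dimension $\ell(w)-\ell(v)$. This proves $ii$).

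If $w=vs_\beta$ covers $v$, the Richardson variety is the orbit of the subgroup $K_\beta\cong SU(2)$, and $R_{v,w}$ is the sphere $p(K_\beta\dot v^{-1})$ without its poles. The integral of $\theta_H$ over a fibre of the Hopf bundle $K_\beta\dot v^{-1}\to p(K_\beta\dot v^{-1})$ is $\pm2\pi\langle\Lambda,\beta^\vee\rangle$. This gives $iii$).

On the leaves of $K$ we have $\iota_{H_K}\omega=\theta_H$, so $L_V\omega=-\kappa$ on $X_w$. Since $\psi_t^*\omega\to0$, we get $iv$).

In (\ref{piK}) choose each $e^i$ in $\mathfrak a$ or in a root space $\g_\alpha$. Then $e_i$ lies in $\mathfrak t$ or in $\g_\alpha\oplus\g_{-\alpha}$, respectively. The corresponding term of $\{f\circ\psi_t,h\circ\psi_s\}$ is $O(1)$ in the first case and $O(e^{t\alpha(H)}e^{-s\alpha(H)})$ in the second. This proves $v$) for $s\ge t$, and antisymmetry gives the other case.

Finally, $\exp(-tH)n^{-1}\exp(tH)$ tends to the identity at rate $e^{-t}$, locally uniformly in $n\in U$. By (\ref{groupoid}) this gives $vi$).
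\end{proof}

For $u\in\W$ the closed sets $\bigcup_{v\not\ge u}X_v$ and $\bigcup_{v\ge u}X^v$ are disjoint. We choose a $T$-invariant function $f_u\in C^\infty(X)$ equal to $1$ near the first and to $0$ near the second. We give $\m_w^\pm$ $T$-invariant norms for which the root spaces are orthogonal. We scale them so that the maps $\chi_w$ embed the boxes $|y|,|z|\le2$ disjointly, and so that every $f_u$ is constant on each box.

\section{The polarization}

In this section we construct the integrable system. We first describe the leaves near infinity, then we study their Liouville flows, and finally we pass to the groupoid.

\subsection{Broken trajectories}

A {\it trajectory space} $\N$ is either a leaf $X_w$, with time interval $J=[0,\infty)$, or a manifold $R_{v,w}$ with $v<w$, with time interval $J=\R$. For $x\in\N$ we write $x(t)=\psi_t(x)$. We call $u\in\W$ {\it admissible} if $u\le w$ and, in the case of $R_{v,w}$, also $u\not\le v$. On $\N$ we define
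\begin{equation}\label{forms}
\omega=\int_J\psi_t^*\kappa\,dt\;,\qquad
\lambda=-\int_Jt\,\psi_t^*(\iota_V\kappa)\,dt\;,\qquad
\nu_u=\int_J\big(f_u\circ\psi_t-1_{t<0}\big)\,dt\;,
\end{equation}
for $u$ admissible. The integrals converge locally uniformly with all derivatives. An integration by parts gives $d\lambda=\omega$. Roughly, $\nu_u$ is the time at which the trajectory rises above $u$.

Let $M_{v,w}$ be the set of points of $R_{v,w}$ of the form $\chi_v(0,z)$ with $|z|=1$. We identify $M_{v,w}\times\R$ with $R_{v,w}$ by $(m,t)\mapsto\psi_{-t}(m)$. In these coordinates $\omega$, $\lambda-t\,\iota_{\partial_t}\omega$ and $\nu_u-t$ are invariant under translations of $t$.

Consider a chain $v_0<v_1<\dots<v_k=w$ in $\W$ and the product
$$\Pi=X_{v_0}\times R_{v_0,v_1}\times\dots\times R_{v_{k-1},v_k}\;.$$
Its points are pairs $(\bm,\bt)$, with $\bm=(m_0,\dots,m_k)\in X_{v_0}\times\prod_jM_{v_{j-1},v_j}$ and $\bt=(t_1,\dots,t_k)$. We put $t_0=0$. When $\N=R_{v,w}$ we require $v_0=v$, and we omit the first factor together with $m_0$ and $t_0$.

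The {\it gap} $g$ is the smallest of the differences $t_j-t_{j-1}$, or $\infty$ if there are none. The {\it concatenation} of $(\bm,\bt)$ is the curve $\bar x(t)=m_j(t-t_j)$, where $t_j$ is the time closest to $t$. A sequence $x_n\in\N$ {\it converges to $\bm$ with times $\bt^n$} if the gaps of $\bt^n$ tend to infinity and the uniform distance on $J$ between $x_n(t)$ and the concatenation of $(\bm,\bt^n)$ tends to zero.

Let $\omega^\Pi,\lambda^\Pi$ be the sums of the forms (\ref{forms}) of the factors. For admissible $u$ let $j(u)$ be the least $j$ with $u\le v_j$, and let $\nu_u^\Pi$ be the function $\nu_u$ of the factor $j(u)$. Finally, put $E=\sum_jt_j\partial_{t_j}$.

The first two statements below are the compactness and gluing theorems of Morse theory, see \cite{Sch}. We prove them because we need the third.

\begin{lem}\label{lem_gluing}
\begin{itemize}
\item[i)] Every sequence in $\N$ has a subsequence that converges, for some chain.
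\item[ii)] Fix a chain and a relatively compact open set $\Omega$ of values of $\bm$. For large $g_0$ there is an open embedding of $\{\bm\in\Omega,\ g>g_0\}\subset\Pi$ into $\N$, which we call a {\bf chart}. A sequence converging to $\bm\in\Omega$ with times $\bt^n$ lies eventually in the chart, with coordinates $(\bm+o(1),\bt^n+o(1))$.
\item[iii)] In a chart, the following are $O(e^{-g/4})$ together with all their derivatives in $(\bm,\bt)$: the difference $x(t)-\bar x(t)$, uniformly in $t$, and
$$\omega-\omega^\Pi,\qquad(\lambda-\iota_E\omega)-(\lambda^\Pi-\iota_E\omega^\Pi),\qquad\nu_u-\nu_u^\Pi,\qquad E(\nu_u-\nu_u^\Pi)\;.$$
\end{itemize}
\end{lem}

\begin{proof}
We embed $X$ in a euclidean space, so that differences make sense.

$i$) Let $\N=X_w$. After passing to a subsequence, $x_n$ tends in $X$ to some $m_0\in X_{v_0}$ with $v_0\le w$. If $v_0=w$ we are done. Otherwise the trajectories enter the box of $v_0$ with $0\ne z\to0$. They reach $|z|=1$ at times $t_1^n\to\infty$, at points with $y\to0$. A subsequence of these points tends to some $m_1\in M_{v_0,v_1}$ with $v_0<v_1\le w$. We repeat the argument until we reach $w$. The uniform convergence follows from the linearity of the flow in the boxes. For $\N=R_{v,w}$ we start from the point where $x_n(t)$ meets $M_{v,w}$.

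$ii$) Choose $a>0$ so large that, for $\bm$ near $\overline\Omega$, each $m_j(a)$ has the form $\chi_{v_j}(y,0)$ with $|y|<1$. Put $\varepsilon_j=e^{-(t_j-t_{j-1}-a)}$. We look for trajectories that cross the box of $v_{j-1}$ during $[t_{j-1}+a,t_j]$, so that there
\begin{equation}\label{passage}
x(t)=\chi_{v_{j-1}}\big(e^{-(t-t_{j-1}-a)D_+}y_j,\ e^{-(t_j-t)D_-}z_j\big)\;,\qquad |y_j|<1,\quad|z_j|=1\;.
\end{equation}
The entry and exit points of this passage are
$$i_j=\chi_{v_{j-1}}(y_j,\varepsilon_j^{D_-}z_j)\;,\qquad o_j=\chi_{v_{j-1}}(\varepsilon_j^{D_+}y_j,z_j)\;.$$
They are smooth in $\varepsilon_j$ at $\varepsilon_j=0$, because the entries of $D_\pm$ are integers. Put also $i_{k+1}=\chi_w(y_{k+1},0)$. For $\N=R_{v,w}$ we set $y_1=0$, omit $\varepsilon_1$, and use (\ref{passage}) for all $t\le t_1$. The passages join into a trajectory of $\N$ exactly when
\begin{equation}\label{matching}
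\psi_a(o_j)=i_{j+1}\;,\qquad j=1,\dots,k\;.
\end{equation}

At $\varepsilon=0$ these equations decouple. Their solutions are parametrized by $\bm$, through $m_j=o_j$ and $m_0=\psi_{-a}(i_1)$. They are cut out transversally, since $X_{v_j}$ is invariant under the flow and transverse to $X^{v_{j-1}}$. By the implicit function theorem, the solutions near $\overline\Omega\times\{0\}$ are parametrized diffeomorphically by $(\bm,\varepsilon)$. This defines the map from $\{\bm\in\Omega,\ g>g_0\}$ to $\N$.

The flow crosses the hypersurfaces $|z|=1$ transversally. So the times $t_j$, and then $y_j$, $z_j$ and $\bm$, are locally smooth functions of the trajectory. As $\dim\Pi=\dim\N$, the map is a local diffeomorphism. A sequence converging to $\bm\in\Omega$ with times $\bt^n$ crosses these hypersurfaces at times $t_j^n+o(1)$, and stays in the relevant box during each passage. It therefore gives solutions of (\ref{matching}) tending to $(\bm,0)$, which proves the last assertion of $ii$).

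To prove injectivity, suppose that two sequences of parameters with gaps tending to infinity give the same trajectories. Their concatenations become uniformly close, so the differences of their times tend to zero. Crossing times are locally unique, hence the parameters eventually agree. Thus the map is injective for large $g_0$.

$iii$) On $[t_j,t_j+a]$ the point $x(t)$ is a smooth function of $(t-t_j,\bm,\varepsilon)$, equal to $m_j(t-t_j)$ at $\varepsilon=0$. Elsewhere it is given by (\ref{passage}) or by $\psi_{t-t_k-a}(i_{k+1})$, with $y_j,z_j$ smooth in $(\bm,\varepsilon)$. On either half of a passage, $\bar x(t)$ is obtained by putting $\varepsilon=0$ in $y_j,z_j$ and dropping the term that comes from the farther end. That end is at distance at least $g/2$.

Let $\delta(t)=\min_j|t-t_j|$ and $D=t\partial_t+E$. We have $D(t-t_j)=t-t_j$ and $D\varepsilon_j=-(t_j-t_{j-1})\varepsilon_j=O(e^{-g/2})$. Write $d$ for the differential in $(\bm,\bt)$. The formulas above give the following bounds, with all derivatives in $(\bm,\bt)$:
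$$x-\bar x,\ \ Dx-D\bar x=O(e^{-g/4})\;,\qquad dx,\ d\bar x,\ Dx,\ D\bar x=O(e^{-\delta(t)/2})\;.$$

By (\ref{forms}), $\omega$ is the integral over $J$ of the pullback of $\kappa$ by $x(t)$, and
$$\lambda-\iota_E\omega=-\int_J\kappa_{x(t)}\big(Dx(t),dx(t)\big)\,dt\;.$$
Both integrands contain two decaying factors. We differentiate under the integral sign and then replace $x$ by $\bar x$, one factor at a time. The error in the integrand is $O(e^{-g/4}e^{-\delta(t)/2})$, and its integral is $O(e^{-g/4})$. Next we extend the integral of each piece $m_j(t-t_j)$ to its whole time interval. This only adds times with $|t-t_j|\ge g/2$, and contributes $O(e^{-g/4})$. What results is $\omega^\Pi$, respectively $\lambda^\Pi-\iota_E\omega^\Pi$.

Finally, $f_u$ is constant during each passage. Hence $\nu_u-t_{j(u)}$ is a smooth function of $(\bm,\varepsilon)$. Its value at $\varepsilon=0$ is $\nu_u^\Pi-t_{j(u)}$, because $f_u=1$ along the pieces with $j<j(u)$ and $f_u=0$ along those with $j>j(u)$. This gives the last two estimates.
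\end{proof}

Finitely many charts cover $\N$. Indeed, take for each chain an exhaustion by sets $\Omega$. If no finite union of the resulting charts covered $\N$, some sequence would eventually avoid each of them, against $i$) and $ii$).

\subsection{The Liouville flow}

\begin{lem}\label{lem_nondeg}
The form $\omega$ is symplectic on every trajectory space.
\end{lem}

\begin{proof}
For leaves this is Proposition \ref{prop_flow} $iv$). For $R_{v,w}$ it suffices to treat a point $m_1\in M_{v,w}$. Use a chart of $X_w$ for the chain $v<w$, at the points $(m_0,m_1,t_1=s)$, with $m_0$ fixed and $s\to\infty$. Choose smooth functions $h_i$ on $X$ whose differentials give a basis of $T^*_{m_0}X_v$. Choose likewise $h_i'$ giving a basis of $T^*_{m_1}R_{v,w}$.

By Lemma \ref{lem_gluing} $iii$), the differentials of $h_i$ and $h_i'\circ\psi_s$ at these points converge to a basis of the cotangent space of $\Pi$. Their Poisson brackets stay bounded, by Proposition \ref{prop_flow} $v$). So the matrix of $\omega^{-1}$ stays bounded while $\omega$ tends to $\omega^\Pi$. Hence $\omega^\Pi$ is nondegenerate, and so is its summand on $R_{v,w}$.
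\end{proof}

We define the Liouville vector field $Z$ on $\N$ by $\iota_Z\omega=\lambda$. Its flow $\Phi_s$ commutes with $T$ and satisfies $\Phi_s^*\lambda=e^s\lambda$. On $\Pi$ the sum of the Liouville fields of the factors is $Z^\Pi=E+Y$, where the coefficients of $Y$ depend only on $\bm$. By Lemmas \ref{lem_gluing} and \ref{lem_nondeg}, in every chart with $g_0$ large enough we have
\begin{equation}\label{Z_chart}
Z=E+Y+O(e^{-g/4})\;,
\end{equation}
with all derivatives.

In a chart, $\nu_u-t_{j(u)}$ is bounded, and so are its first derivatives and its derivative along $E$. Therefore $Z\nu_u-\nu_u$ is bounded in each chart, and hence on all of $\N$. The map $(\nu_u)_u$ is proper, since $\nu_{v_j}-t_j$ is bounded in each chart. It follows that $Z$ is complete. Moreover, the derivative of $e^{-s}\nu_u\circ\Phi_s$ with respect to $s$ is uniformly $O(e^{-s})$. We can thus define a continuous $T$-invariant function on $\N$ by
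\begin{equation}\label{def_mu}
\mu_u=\lim_{s\to\infty}e^{-s}\,\nu_u\circ\Phi_s\;.
\end{equation}
It satisfies, for $s\ge0$,
\begin{equation}\label{mu_prop}
|\mu_u-e^{-s}\nu_u\circ\Phi_s|\le Ce^{-s}\;,\qquad\mu_u\circ\Phi_s=e^s\mu_u\;.
\end{equation}
On $R_{v,w}$ we have $Z=t\partial_t+Y$, so $\Phi_s$ turns a translation by $t$ into a translation by $e^st$. Hence $\mu_u(m,t)=t+\mu_u(m)$.

The next lemma controls the behaviour of $\mu_u$ when one leaf approaches another.

\begin{lem}\label{lem_limit}
If $x_n\in X_w$ converges to $\bm$ with times $\bt^n$, then for every $u\le w$
$$\mu_u(x_n)-t^n_{j(u)}\longrightarrow\mu_u(m_{j(u)})\;.$$
\end{lem}

\begin{proof}
Fix $s>0$. Under the flow $\Phi^\Pi$ of $Z^\Pi$ the component $\bm$ evolves independently of $\bt$. Choose $\Omega$ containing its orbit for the times in $[0,s]$, and let $p_n\in\Pi$ be the coordinates of $x_n$ in the corresponding chart. By (\ref{Z_chart}) the gaps remain large during this time. The field $E+Y$ has bounded derivatives, so Gronwall's inequality shows that the coordinates of $\Phi_s(x_n)$ differ from $\Phi_s^\Pi(p_n)$ by $o(1)$. By Lemma \ref{lem_gluing} $iii$),
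$$\nu_u(\Phi_sx_n)-\nu_u^\Pi(\Phi_s^\Pi p_n)\longrightarrow0\;.$$
Now apply (\ref{mu_prop}) on $X_w$ and on the factor $j(u)$ of $\Pi$. We obtain
$$\limsup_n\big|\mu_u(x_n)-t^n_{j(u)}-\mu_u(m_{j(u)})\big|\le2Ce^{-s}\;,$$
where $C$ does not depend on $s$. Letting $s\to\infty$ proves the lemma.
\end{proof}

\subsection{The integrable system}

Let $\Delta$ be the set of nondecreasing right continuous paths $\gamma:[0,\infty)\to\W$. A path is determined by the numbers
$$\gamma_u=\inf\{t:\gamma(t)\ge u\}\in[0,\infty]\;,\qquad u\in\W\;.$$
They realize $\Delta$ as a compact subset of $[0,\infty]^\W$. The map $\gamma\mapsto\int_0^\infty e^{-t}\delta_{\gamma(t)}dt$ identifies it with the order complex of $\W$.

Let $\Delta_w$ be the set of paths with final value $w$. It is a closed cone in the space of the finite coordinates $\gamma_u$, $u\le w$. The {\it face} of a chain $v_0<\dots<v_k=w$ consists of the paths that take exactly these values. It is parametrized by the jump times $0<\tau_1<\dots<\tau_k$. The faces of maximal chains, for which $v_0=e$ and $k=\ell(w)$, are the {\it chambers} of $\Delta_w$. Their union is dense in $\Delta_w$. The {\it weight} of $\gamma\in\Delta_w$ is
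$$\wt(\gamma)=\int_0^\infty\big(\gamma(t)\Lambda-w\Lambda\big)\,dt\;.$$

We extend $\mu_u$ to $X$ by the value $\infty$ on the leaves $X_w$ with $w\not\ge u$, and we write $\mu=(\mu_u)_{u\in\W}$. On the groupoid we define
$$c_u=\mu_u\circ\rng-\mu_u\circ\src\ \ \hbox{ over $X_w$ if $w\ge u$}\;,\qquad c_u=0\ \ \hbox{ over the other leaves}\;.$$

\begin{thm}\label{thm_system}
\begin{itemize}
\item[i)] The map $\mu:X\to\Delta$ is continuous. It sends $X_w$ properly onto $\Delta_w$, with connected fibres.
\item[ii)] Over the chamber of $v_0<\dots<v_\ell=w$ the map $\mu$ is a smooth fibration by lagrangian tori of $X_w$. The integrals of $\lambda$ over a suitable basis of cycles are
$$2\pi\,b(v_{j-1},v_j)\,\tau_j\;,\qquad j=1,\dots,\ell\;.$$
The preimage of the union of the chambers has full measure in $X_w$.
\item[iii)] The momentum map of $T$ on $X_w$ that vanishes at $x_w$ is $\wt\circ\mu$.
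\item[iv)] The functions $c_u$ are continuous cocycles on $\G$. The map $F=(e^{-\mu_u\circ\src},c_u)_{u\in\W}$ is a multiplicative integrable system, and as a groupoid
$$\G_F=\{(\gamma,\gamma')\in\Delta\times\Delta:\gamma(\infty)=\gamma'(\infty)\}\;.$$
\end{itemize}
\end{thm}

\begin{proof}
{\it Values and continuity.} In a chart of $X_w$ the vector $(\nu_u)_u$ is at bounded distance from the path that equals $v_j$ on $[t_j,t_{j+1})$. So it is at bounded distance from the closed cone $\Delta_w$ on all of $X_w$, and (\ref{def_mu}) gives $\mu(X_w)\subset\Delta_w$. This map is proper by (\ref{mu_prop}).

Let $x_n\to x$ in $X$. Passing to a subsequence, we may assume that $x_n\in X_w$ converges to some $\bm$ with $m_0=x\in X_{v_0}$. By Lemma \ref{lem_limit}, $\mu_u(x_n)\to\mu_u(x)$ if $u\le v_0$, and $\mu_u(x_n)\to\infty$ otherwise. Hence $\mu$ is continuous.

We shall use the following consequence of Lemma \ref{lem_limit}.
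\begin{itemize}
\item[$(*)$] Let $\mu(x_n)$ lie in a fixed face, with $\tau_1$ and all $\tau_j-\tau_{j-1}$ tending to infinity. Then every convergent subsequence of $x_n$ has the chain of that face, and its times are $\tau_j+O(1)$.
\end{itemize}
Indeed, group together the elements $u\le w$ for which the sequences $\mu_u(x_n)$ differ by bounded amounts. Both for the chain of the face and for the chain of the limit, these groups are the sets $\{u\le v_j,\ u\not\le v_{j-1}\}$, in the same order.

\smallskip
{\it Chambers.} For a maximal chain $X_{v_0}$ is a point and the $M_{v_{j-1},v_j}$ are circles. So we can take for $\Omega$ the whole torus, with angles $\vartheta_j$. Write $b_j=b(v_{j-1},v_j)$. By Proposition \ref{prop_flow} $iii$) and $T$-invariance, the angles can be oriented so that $\omega^\Pi=\sum_jb_j\,dt_j\wedge d\vartheta_j$, and $Y$ has constant coefficients. Thus (\ref{Z_chart}) gives
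$$Zt_j=t_j+a_j+r_j\;,$$
with $a_j$ constant and $r_j=O(e^{-g/4})$.

For large $g_1$ the region $g>g_1$ is invariant under $\Phi_s$ for $s\ge0$, and $g\circ\Phi_s\ge e^sg/2$ on it. There
$$\mu_{v_j}=\lim_{s\to\infty}e^{-s}t_j\circ\Phi_s=t_j+a_j+\int_0^\infty e^{-s}\,r_j\circ\Phi_s\,ds\;.$$
The derivatives of $Z$ are bounded, so each derivative of $\Phi_s$ grows at most exponentially in $s$. The derivatives of $r_j$ at $\Phi_s(x)$ are $O(\exp(-e^sg/8))$. Hence the integral is smooth, and it tends to zero with all derivatives as $g\to\infty$.

By $(*)$, the part of the chamber where $\tau_1$ and all $\tau_j-\tau_{j-1}$ are large has its whole preimage in this region. Over that part, therefore, $\mu$ is a submersion, and each fibre is the graph of a map $\vartheta\mapsto\bt$. Scaling brings any point of the chamber into that part. By (\ref{mu_prop}), $\mu$ is a smooth torus fibration over the entire chamber. Since $\mu$ is proper and the chambers are dense, it follows also that $\mu(X_w)=\Delta_w$.

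From $\Phi_s^*\omega=e^s\omega$ and (\ref{mu_prop}) we get
$$\{\mu_{v_i},\mu_{v_j}\}\circ\Phi_s=e^s\{\mu_{v_i},\mu_{v_j}\}\;.$$
At any point over the chamber the left side stays bounded as $s\to\infty$. So the brackets vanish and the tori are lagrangian.

On the fibre over $e^s\gamma$ the times are $O(e^s)$ and the gap is at least a fixed multiple of $e^s$. Lemma \ref{lem_gluing} $iii$) then gives $\lambda=\sum_jb_jt_j\,d\vartheta_j+O(1)$ on this fibre. The integral of $\lambda$ over its $j$-th cycle is thus $2\pi b_je^s\tau_j+O(1)$. It is also $e^s$ times the same integral on the fibre over $\gamma$, which must therefore be $2\pi b_j\tau_j$.

\smallskip
{\it Measure.} Let $S_r$ be the set of $x\in X_w$ such that $\mu_w(x)\le r$ and $\mu(x)$ lies in no chamber. The Liouville density is bounded in each chart. A chart with $k<\ell$ meets $S_r$ in a set of volume $O(r^k)$. In a chart with $k=\ell$ the gap is bounded on $S_r$, so the volume is $O(r^{\ell-1})$. Hence ${\rm vol}(S_r)=O(r^{\ell-1})$. On the other hand $S_{e^s}=\Phi_s(S_1)$ has volume $e^{\ell s}{\rm vol}(S_1)$. So all these volumes are zero.

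\smallskip
{\it Connectedness.} Let $x,x'$ lie in the fibre over $\gamma$. Choose $s_n\to\infty$ such that $\Phi_{s_n}x$ and $\Phi_{s_n}x'$ converge. By $(*)$ both limits belong to the chain of $\gamma$, with times $e^{s_n}\tau_j+O(1)$. By Proposition \ref{prop_flow} $ii$) they lie in a common connected set $\Omega$. In the corresponding chart we can join $\Phi_{s_n}x$ to $\Phi_{s_n}x'$ by a curve on which $\mu=e^{s_n}\gamma+O(1)$. Applying $\Phi_{-s_n}$, we join $x$ to $x'$ by a curve on which $\mu=\gamma+O(e^{-s_n})$. By properness, these curves lie eventually in any given neighbourhood of the compact fibre. So the fibre is connected. This completes $i$) and $ii$).

\smallskip
{\it Momentum map.} For $\zeta\in\mathfrak t$ let $\zeta_X$ be its generator on $X$ and put $h(p(k))={\rm Im}(H,\Ad_k\zeta)$. Then $dh=-\iota_{\zeta_X}\kappa$ and $h(x_v)=(v\Lambda)(-i\zeta)$. The $\zeta$-component of the momentum map is $\lambda(\zeta_X)$. Integrating by parts in (\ref{forms}), we find
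$$\lambda(\zeta_X)(x)=\int_0^\infty\big(h(x(t))-h(x_w)\big)\,dt\;.$$
By (\ref{passage}) this differs from $\wt(\mu(x))(-i\zeta)$ by a bounded amount in each chart. Both functions are multiplied by $e^s$ under $\Phi_s$, so they coincide.

\smallskip
{\it The groupoid.} The $c_u$ are clearly cocycles. Let $\sigma_n\to\sigma$ in $\G$. We may assume that $\src(\sigma_n)\in X_w$ converges to $(\src(\sigma),m_1,\dots,m_k)$ with times $\bt^n$. By Proposition \ref{prop_flow} $vi$), $\rng(\sigma_n)$ converges to $(\rng(\sigma),m_1,\dots,m_k)$, with the same $m_j$ and the same times. We apply Lemma \ref{lem_limit} to both sequences. If $u\le v_0$ it gives $c_u(\sigma_n)\to c_u(\sigma)$. If $u\le w$ and $u\not\le v_0$ it gives $c_u(\sigma_n)\to0=c_u(\sigma)$. If $u\not\le w$ all the terms vanish. Hence $c_u$ is continuous.

The value $F(\sigma)$ carries the same information as the pair $(\mu\src(\sigma),\mu\rng(\sigma))$, and every pair of paths with the same final value occurs. Through $(\gamma,c)$ the image is a subgroupoid of the action groupoid of $\R^\W$ on $(-\infty,\infty]^\W$. So it is a topological groupoid.

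By (\ref{groupoid}), the map $(\src,\rng):\G|_{X_w}\to X_w\times X_w$ is a fibre bundle. Its fibre is the group $U\cap\dot w^{-1}N\dot w$, which is contractible of dimension $\dim X-2\ell(w)$. The preimage of a product of two lagrangian tori is therefore connected, isotropic and of dimension $\dim X$. Together with $ii$), this gives the second condition of Definition \ref{def_system}.
\end{proof}

The system depends only on $\Lambda$. Indeed, another choice of $f_u$ changes $\nu_u$ by a bounded function, which disappears in (\ref{def_mu}).

\section{The quantization}

In this section we identify the Bohr--Sommerfeld groupoid and compute its convolution algebra.

\subsection{The Bohr--Sommerfeld groupoid}

The manifold $\G|_{X_w}$ is contractible, so on it $\Theta$ differs from $\pm(\rng^*\lambda-\src^*\lambda)$ by an exact form. By Theorem \ref{thm_system} $ii$), a level set $(\gamma,\gamma')$ is Bohr--Sommerfeld exactly when each of the two paths lies in the closure of a chamber whose action variables $b(v_{j-1},v_j)\tau_j$ take values in $\hbar\Z$ on it. From now on we measure time in units of $\hbar$. The condition on a path then reads:
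\begin{itemize}
\item[] {\it whenever $\gamma$ jumps from $v$ to $v'$ at a time $t$, there is a chain of covers $v=u_0<\dots<u_r=v'$ such that $t\,b(u_{i-1},u_i)\in\Z$ for all $i$.}
\end{itemize}
Let $\LS\subset\Delta$ be the set of these paths, and put $\LS_w=\LS\cap\Delta_w$.

Let $\LS[n]$ be the set of their restrictions to $[0,n)$. After the change of time $t\mapsto1-t/n$, the condition above is the definition of the Lakshmibai--Seshadri paths of shape $n\Lambda$ \cite{Li}. For $h\in\LS[n]$ we denote by $h_+$ its last value. The weight $\wt_n(h)=\int_0^nh(t)\Lambda\,dt$ is integral \cite{Li}.

At an integer time every jump is allowed. So the paths of $\LS$ that extend $h$ are the concatenations $h\eta$, with $\eta\in\LS$ and $\eta(0)\ge h_+$. For $h,h'\in\LS[n]$ with $h_+=h'_+$ we put
$$O(h,h')=\{(h\eta,h'\eta):\eta\in\LS,\ \eta(0)\ge h_+\}\;.$$

\begin{prop}\label{prop_bs}
We have $\G_F^{bs}=\bigcup_w\LS_w\times\LS_w$. It is an \'etale groupoid over the compact space $\LS$, and the sets $O(h,h')$ form a basis of compact open bisections.
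\end{prop}

\begin{proof}
The first statement has just been proved. The jump times of the paths in $\LS$ lie in a fixed discrete subgroup of $\R$. Hence $\LS$ is closed in $\Delta$, the sets of extensions of the $h\in\LS[n]$ form a basis of compact open sets, and the cocycle $c=(c_u)$ is locally constant on $\G_F^{bs}$.

On $O(h,h')$ the cocycle is constant. Indeed, $c_u$ is determined by $h$ and $h'$ if $u\le h_+$, and it vanishes otherwise. A pair $(\gamma,\gamma')$ is determined by $\gamma$ and $c$. So $O(h,h')$ is exactly the set of pairs such that $\gamma$ extends $h$ and $c$ takes this value, and it is a compact open bisection. Every pair lies in such a set for all $n$ beyond its last jump, and these sets form a basis of its neighbourhoods.
\end{proof}

Let $\B=C^*(\G_F^{bs})$. For fixed $n$ the characteristic functions $e_{h,h'}$ of the sets $O(h,h')$ are matrix units. They span a finite dimensional subalgebra $\B_n$, with one block for each $v\in\W$. We have
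\begin{equation}\label{bratteli}
e_{h,h'}=\sum_{k\in\LS[1],\ k(0)\ge h_+}e_{hk,h'k}\;,
\end{equation}
and $\B$ is the closure of the increasing union of the $\B_n$.

By Theorem \ref{thm_system} $iii$), the momentum map of $T$ on the groupoid descends to the cocycle $\wt(\gamma)-\wt(\gamma')$. This defines an action of $T$ on $\B$, for which $e_{h,h'}$ has weight $\wt_n(h)-\wt_n(h')$. Each orbit $\LS_w$ gives an irreducible representation of $\B$ on $\ell^2(\LS_w)$.

\subsection{The convolution algebra}

Let $0<q<1$. The quantum flag manifold is the algebra $\A=C(K_q/L_q)\subset C(K_q)$ of right $L_q$-invariant elements. The torus $T$ acts on it by left translations, which correspond to our action under the inversion $L\backslash K\cong K/L$. We use the following facts \cite{So,SD,NT}.

For $w\in\W$, the Soibelman representation $\pi_w$ of $C(K_q)$ on ${\cal H}_w=\ell^2(\Z_{\ge0}^{\ell(w)})$ restricts to an irreducible representation of $\A$. These restrictions are pairwise inequivalent and exhaust the irreducible representations of $\A$. The algebra $\A$ has a finite composition series whose subquotients are the algebras of compact operators on the ${\cal H}_w$.

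The space ${\cal H}_w$ carries a unitary representation $t\mapsto S_t$ of $T$ with character
$$\Xi_w=\prod_{\beta>0,\ w^{-1}\beta<0}(1-e^\beta)^{-1}\;.$$
If ${\bf u}$ is the unitary matrix of coefficients of a finite dimensional $K_q$-module, and ${\bf u}_w=({\rm id}\otimes\pi_w)({\bf u})$, then
\begin{equation}\label{covariance}
(t\otimes S_t)\,{\bf u}_w={\bf u}_w\,(w^{-1}tw\otimes S_t)\;.
\end{equation}
For $SU_q(2)$ this is immediate from the formulas for the representation. The general case follows because $\pi_w$ is a tensor product of such representations along a reduced word. In particular $S_t$ implements the action of $T$ on $\A$.

\begin{thm}\label{thm_quantization}
For every flag manifold $X$, every $\hbar>0$ and every $0<q<1$, there is a $T$-equivariant isomorphism
$$\varphi:C^*(\G_F^{bs})\longrightarrow C(K_q/L_q)\;.$$
For each $w\in\W$, the representation $\pi_w\circ\varphi$ is the one on the Bohr--Sommerfeld fibres $\ell^2(\LS_w)$ of the leaf $X_w$.
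\end{thm}

\begin{proof}
By a module we mean a $T$-equivariant finitely generated projective Hilbert $\A$-module. For a module $\M$ let $\ch_w\M$ be the character of $\M\otimes_\A{\cal H}_w$. Its coefficients are finite, since those of $\Xi_w$ are. This defines $R(T)$-linear maps $\ch_w$ on $K_0^T(\A)$.

\smallskip
{\it Step 1. A class whose characters $\ch_w$ all have nonnegative coefficients is the class of a module. Two modules with the same characters are isomorphic.}

The crossed product $\A\rtimes T$ has a finite composition series whose subquotients are direct sums of algebras of compact operators. It is therefore an AF algebra, and its irreducible representations are the pairs $(\pi_w,S)$ twisted by the characters of $T$. The Green--Julg theorem \cite[11.7]{Bl} identifies modules with projections over $\A\rtimes T$. The coefficients of the $\ch_w$ become the ranks in the irreducible representations.

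Represent a class by integer vectors on the levels of a Bratteli diagram. If the class is not positive, every level has a vertex with a negative entry, and each such vertex has a predecessor with a negative entry. By K\"onig's lemma there is an infinite path of such vertices. The inductive limit of the simple modules along this path is an irreducible representation. Ranks in it are finite and are the limits of the entries along the path, so the class has negative rank there. This proves the first assertion. It also shows that a class with vanishing characters is zero. The second assertion follows, since projections over an AF algebra have cancellation.

\smallskip
{\it Step 2. For $a\in R(T)$ and $\varrho\in R(L)$ there is a class with characters $a\,w(\varrho)\,\Xi_w$.}

By linearity we may take $a=1$ and $\varrho$ irreducible. Then $\varrho$ is the character of an $L_q$-submodule of some $K_q$-module. Let $Q$ be the orthogonal projection onto this submodule. The projection ${\bf u}(Q\otimes1){\bf u}^*$ has entries in $\A$ and is $T$-invariant. By (\ref{covariance}), its range in the representation $\pi_w$ has character $w(\varrho)\,\Xi_w$.

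\smallskip
{\it Step 3. For $n\ge0$ and $v\in\W$ there is a module $\M_{n,v}$ with}
$$\ch_w\M_{n,v}=e^{-nw\Lambda}\,\Gamma_{v,w}\;,\qquad\Gamma_{v,w}=\sum_{\eta\in\LS_w,\ \eta(0)\ge v}e^{\wt(\eta)}\;.$$

Let $Y^v\subset G/P$ be the opposite Schubert variety of $v$, and let $C_w=BwP/P$. By \cite{LL}, the dual of the space of sections on $Y^v\cap\overline{C_w}$ of the line bundle of weight $n\Lambda$ has character $\sum e^{\wt_n(h)}$, where $h$ runs over the paths in $\LS[n]$ with all values in $[v,w]$. Extend these paths by the constant value $w$, divide the sections by the extremal section defining $C_w$, and let $n\to\infty$. We find that $\Gamma_{v,w}$ is the character of the graded dual of $\C[Y^v\cap C_w]$. In particular $\Gamma_{e,w}=\Xi_w$.

The intersection of $Y^v$ with $C_w$ is transverse. So $\Gamma_{v,w}/\Xi_w$ is the localization at $w$ of the dual of the class $[{\cal O}_{Y^v}]\in K_T(G/P)$. As $G$ is simply connected, $K_T(G/P)$ is generated over $R(T)$ by homogeneous bundles: for $G/B$ see \cite{KK}, and the general case follows by push-forward. Hence there are $a_i\in R(T)$ and $\varrho_i\in R(L)$ such that $\Gamma_{v,w}=\sum_ia_i\,w(\varrho_i)\,\Xi_w$ for all $w$. Since $e^{-n\Lambda}\in R(L)$, Steps 1 and 2 give the module.

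\smallskip
{\it Step 4. The homomorphism.} Cutting the paths at time $1$, we get
$$\Gamma_{v,w}=\sum_{k\in\LS[1],\ k(0)\ge v}e^{\wt_1(k)-w\Lambda}\,\Gamma_{k_+,w}\;.$$
Write $\C_\omega$ for the one dimensional representation of $T$ of weight $\omega$. By Step 1 we can choose equivariant unitary isomorphisms
$$\A\cong\M_{0,e}\;,\qquad\M_{n,v}\cong\bigoplus_{k\in\LS[1],\ k(0)\ge v}\C_{\wt_1(k)}\otimes\M_{n+1,k_+}\;.$$
Composing them, we obtain for each $n$ a decomposition
$$\A\cong\bigoplus_{h\in\LS[n]}\C_{\wt_n(h)}\otimes\M_{n,h_+}\;.$$
Let $\varphi(e_{h,h'})\in{\rm End}_\A(\A)=\A$ be the partial isometry that carries the summand $h'$ onto the summand $h$ by the identity of $\M_{n,h_+}$. These elements are matrix units of weight $\wt_n(h)-\wt_n(h')$, and they satisfy (\ref{bratteli}). They define a unital equivariant homomorphism $\varphi:\B\to\A$. It is injective on each $\B_n$, because $\M_{n,v}\ne0$, and hence it is injective.

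\smallskip
{\it Step 5. Surjectivity.} The subalgebra $C(\LS)$ of $\B$ acts on each weight space of ${\cal H}_w$, and these spaces are finite dimensional. The range of $\pi_w\varphi(e_{h,h})$ has character
$$e^{\wt_n(h)-nw\Lambda}\,\Gamma_{h_+,w}=\sum_{\gamma\in\LS_w\ {\rm extending}\ h}e^{\wt(\gamma)}\;.$$
This holds for all $h$. So the joint spectrum of $C(\LS)$ on the space of weight $\omega$ is $\{\gamma\in\LS_w:\wt(\gamma)=\omega\}$, with multiplicity one. Thus ${\cal H}_w$ has an orthonormal basis of joint eigenvectors indexed by $\LS_w$.

Any two of these vectors are connected by a matrix unit. So $\pi_w\circ\varphi$ is irreducible, and it is the representation of the orbit $\LS_w$. Different $w$ give disjoint sets of eigenvalues, hence inequivalent representations. Therefore the irreducible representations of $\A$ remain irreducible and inequivalent on $\varphi(\B)$. Since $\A$ is of type I, the Stone--Weierstrass theorem \cite[11.1.6]{Di} gives $\varphi(\B)=\A$.
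\end{proof}

The equivariance includes the modular theory. The modular vector field of $X$ for the invariant volume is generated by an element of $\mathfrak t$ proportional to the half sum $\rho$ of the positive roots \cite{ELW}. By Theorem \ref{thm_system} $iii$), the modular function of $\G$ is constant on the level sets of $F$, and is a multiple of $(\rho,\wt(\gamma)-\wt(\gamma'))$. The modular group of the Haar state of $\A$ is the translation by the same one parameter subgroup of $T$. Hence $\varphi$ identifies the two, up to a rescaling of time.

\subsection{An example: $X=T\backslash SU(3)$}

Take $\Lambda=\rho=\alpha_1+\alpha_2$. The cone of the open leaf has four chambers. Two of them are described by
$$
\begin{array}{lll}
e<s_1<s_1s_2<w_0\;,&\quad b=(1,1,1)\;,&\quad\wt=(\tau_1+\tau_2)\alpha_1+(\tau_2+\tau_3)\alpha_2\;,\\[1mm]
e<s_1<s_2s_1<w_0\;,&\quad b=(1,2,1)\;,&\quad\wt=(\tau_1+\tau_3)\alpha_1+2\tau_2\alpha_2\;,
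\end{array}
$$
and the other two are obtained by exchanging the indices of the simple roots. The momentum map supplies two action variables, and $\mu$ supplies the third.

The first chamber has no Bohr--Sommerfeld point of weight $\alpha_1+\alpha_2$ in its closure. The second has exactly one, namely $\tau=(0,\frac12,1)$, which is allowed because the middle action variable is $2\tau_2$. By symmetry there are two such points in all. This is the multiplicity of $\alpha_1+\alpha_2$ in ${\cal H}_{w_0}$.

\subsection{Comparison with earlier constructions}

For $\C P^n$ and $\Lambda$ the first fundamental weight, $\W$ is a chain, all the $b(v,w)$ equal $1$, and $\Delta$ is a simplex. The map $\wt$ is injective on each $\Delta_w$, so $\mu$ is determined by the momentum map. We recover the toric system and the groupoid of \cite{BCQT} for the standard Poisson structure.

The groupoid $\G_F^{bs}$ is a path model counterpart of the crystal groupoid that Sims and Yuncken \cite{SY} attach to a flag manifold, building on \cite{MY}. Those constructions start from the quantum group and let $q$ tend to $0$. Here the paths come from the Poisson manifold, and the quantum group enters only in the final comparison. That comparison uses the standard existence argument from the classification of AF algebras. Classification methods have also been used by Brzezi\'nski, Kr\"ahmer, \'O Buachalla and Strung to obtain graph models of quantum flag manifolds.

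Several ideas in section 4 have antecedents. Chains in the Bruhat order index the components of Chiriv\`\i's degeneration of Schubert varieties \cite{Ch}. They also index the boundary strata of Knutson's resolution of Richardson varieties \cite{Kn}, which is an algebraic analogue of our space of broken trajectories. Lakshmibai--Seshadri paths arise from geodesics in buildings in \cite{KM}. An integrable system is obtained as a tropical limit of Poisson maps in \cite{ALL}. The limit (\ref{def_mu}) is the familiar one that produces canonical heights and semiconjugacies of expanding maps.

\section{Concluding remarks}

We have not determined the shape of the singular fibres of $\mu$. They are compact and connected, and together they have measure zero, but we have not shown that they are isotropic. Involutivity does hold on the whole of each leaf in a weak sense. The brackets $\{\nu_u,\nu_{u'}\}$ are bounded in every chart, so $\mu$ is a uniform limit of the smooth maps $e^{-s}\nu\circ\Phi_s$, whose components have brackets $O(e^{-s})$. It would be interesting to know whether the Liouville fields of the $R_{v,w}$ are gradient-like. The singular fibres should then be built from isotropic skeleta.

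The continuity of the cocycles rests on the fact that the flow contracts the group $U=L^\perp$. This fails for the group $K$ itself, whose groupoid also contains $A$, and our theorems do not cover that case. Neither do they cover quotients by coisotropic subgroups that are not Poisson subgroups, such as the compact symmetric spaces. For these, the first question is whether the symplectic leaves are again the stable manifolds of a natural flow.

\begin{thebibliography}{99}

\bibitem{ALL} A. Alekseev, J. Lane, Y. Li, {\it The $U(n)$ Gelfand--Zeitlin system as a tropical limit of Ginzburg--Weinstein diffeomorphisms}, Philos. Trans. Roy. Soc. A 376 (2018).

\bibitem{Bl} B. Blackadar, {\it K-theory for operator algebras}, 2nd ed., Cambridge University Press, 1998.

\bibitem{BCQT} F. Bonechi, N. Ciccoli, J. Qiu, M. Tarlini, {\it Quantization of Poisson manifolds from the integrability of the modular function}, Comm. Math. Phys. 331 (2014), arXiv:1306.4175.

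\bibitem{BCST} F. Bonechi, N. Ciccoli, N. Staffolani, M. Tarlini, {\it On the integration of Poisson homogeneous spaces}, J. Geom. Phys. 58 (2008).

\bibitem{BCST2} F. Bonechi, N. Ciccoli, N. Staffolani, M. Tarlini, {\it The quantization of the symplectic groupoid of the standard Podle\'s sphere}, J. Geom. Phys. 62 (2012), arXiv:1004.3163.

\bibitem{BQT} F. Bonechi, J. Qiu, M. Tarlini, {\it Complete integrability from Poisson--Nijenhuis structures on compact hermitian symmetric spaces}, J. Symplectic Geom. 16 (2018).

\bibitem{BIL} H. Bursztyn, D. Iglesias-Ponte, J.-H. Lu, {\it Dirac geometry and integration of Poisson homogeneous spaces}, J. Differential Geom. 126 (2024).

\bibitem{Ch} R. Chiriv\`\i, {\it LS algebras and application to Schubert varieties}, Transform. Groups 5 (2000).

\bibitem{Di} J. Dixmier, {\it $C^*$-algebras}, North-Holland, 1977.

\bibitem{ELW} S. Evens, J.-H. Lu, A. Weinstein, {\it Transverse measures, the modular class and a cohomology pairing for Lie algebroids}, Quart. J. Math. 50 (1999).

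\bibitem{GS} V. Guillemin, S. Sternberg, {\it The Gelfand--Cetlin system and quantization of the complex flag manifolds}, J. Funct. Anal. 52 (1983).

\bibitem{H} E. Hawkins, {\it A groupoid approach to quantization}, J. Symplectic Geom. 6 (2008).

\bibitem{KM} M. Kapovich, J. Millson, {\it A path model for geodesics in Euclidean buildings and its applications to representation theory}, Groups Geom. Dyn. 2 (2008).

\bibitem{KRR} S. Khoroshkin, A. Radul, V. Rubtsov, {\it A family of Poisson structures on hermitian symmetric spaces}, Comm. Math. Phys. 152 (1993).

\bibitem{Kn} A. Knutson, {\it Stable map quotients (and orbifold log resolutions) of Richardson varieties}, preprint.

\bibitem{KK} B. Kostant, S. Kumar, {\it $T$-equivariant $K$-theory of generalized flag varieties}, J. Differential Geom. 32 (1990).

\bibitem{LL} V. Lakshmibai, P. Littelmann, {\it Richardson varieties and equivariant $K$-theory}, J. Algebra 260 (2003).

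\bibitem{Li} P. Littelmann, {\it A Littlewood--Richardson rule for symmetrizable Kac--Moody algebras}, Invent. Math. 116 (1994).

\bibitem{LW} J.-H. Lu, A. Weinstein, {\it Poisson Lie groups, dressing transformations, and Bruhat decompositions}, J. Differential Geom. 31 (1990).

\bibitem{MY} M. Matassa, R. Yuncken, {\it Crystal limits of compact semisimple quantum groups as higher-rank graph algebras}, J. Reine Angew. Math. 802 (2023).

\bibitem{NT} S. Neshveyev, L. Tuset, {\it Quantized algebras of functions on homogeneous spaces with Poisson stabilizers}, Comm. Math. Phys. 312 (2012).

\bibitem{Sch} M. Schwarz, {\it Morse homology}, Birkh\"auser, 1993.

\bibitem{Sh} A. J.-L. Sheu, {\it Groupoid approach to quantum projective spaces}, Contemp. Math. 228 (1998).

\bibitem{SY} A. Sims, R. Yuncken, {\it The crystal groupoid of a compact semisimple Lie group and its flag varieties}, arXiv:2610.01208.

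\bibitem{So} Ya. S. Soibelman, {\it The algebra of functions on a compact quantum group, and its representations}, Leningrad Math. J. 2 (1991).

\bibitem{SD} J. V. Stokman, M. S. Dijkhuizen, {\it Quantized flag manifolds and irreducible $*$-representations}, Comm. Math. Phys. 203 (1999).

\end{thebibliography}

\end{document}
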